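\documentclass[11pt]{amsart}
\usepackage{amssymb}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Ex}{\mathbb E}
\newcommand{\Kb}{\overline K}
\newcommand{\hh}{\widehat h}
\newcommand{\cE}{\mathcal E}
\newcommand{\cK}{\mathcal K}
\newcommand{\cT}{\mathcal T}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\Err}{Err}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ord}{ord}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\title[The elliptic Lehmer problem]{Differences of conjugates and the elliptic Lehmer problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that a non-torsion point of degree at most $D$ on an arbitrary elliptic
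curve over a number field has canonical height $\gg D^{-5/2}(\log D)^{-4}$.
This lowers Masser's exponent $3$. We also obtain the exponent $2$ for points
with doubly transitive Galois group, and the exponent $12/7$, in place of David's
$15/8$, for curves with non-integral $j$-invariant.
\end{abstract}
\maketitle

\section{Introduction and statement of results}

This note concerns the elliptic analogue of Lehmer's problem. Let $E$ be an
elliptic curve over a number field $K$, let $\hh$ be its N\'eron--Tate height, and
write $\deg(P):=[K(P):K]$ for $P\in E(\Kb)$. It is conjectured that
$\hh(P)\gg\deg(P)^{-1}$ unless $P$ is a torsion point. Here and throughout,
implied constants depend only on $E$ and $K$.

The first polynomial lower bound is due to Anderson and Masser \cite{AM}. In 1989,
Masser \cite{Ma} proved that non-torsion points of degree at most $D\ge2$ satisfy
\begin{equation}\label{masser}
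\hh(P)\gg D^{-3}(\log D)^{-2}.
\end{equation}
More is known for special curves. Laurent \cite{La} obtained the exponent
$1+\varepsilon$ in the presence of complex multiplication. If the $j$-invariant is
not an algebraic integer, then Hindry and Silverman \cite{HS} obtained the exponent
$2$, which David \cite{Da} reduced to $\frac{15}8$. For a general curve, we know of
no published improvement of the exponent in \eqref{masser}. This raises the question
whether $3$ can be lowered with no hypothesis on the curve, the field, or the point.
Our main result shows that it can.

\begin{theorem}\label{main}
For $D\ge2$, every non-torsion point $P\in E(\Kb)$ of degree at most $D$ satisfies
\[
\hh(P)\gg D^{-\frac52}(\log D)^{-4}.
\]
\end{theorem}

For points with a large Galois group, such as the symmetric group, we reach the
exponent of Hindry and Silverman on every curve.

\begin{theorem}\label{twotrans}
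Let $P\in E(\Kb)$ be a non-torsion point of degree $D\ge2$, and suppose that
$\operatorname{Gal}(\Kb/K)$ acts doubly transitively on its conjugates. Then
$\hh(P)\gg D^{-2}(\log D)^{-4}$.
\end{theorem}

The same tools improve David's exponent.

\begin{theorem}\label{nonint}
Suppose that $j(E)$ is not an algebraic integer. For $D\ge2$, every non-torsion point
$P\in E(\Kb)$ of degree at most $D$ satisfies
$\hh(P)\gg D^{-\frac{12}7}(\log D)^{-2}$.
\end{theorem}

We emphasize that these results fall short of the conjectured exponent $1$. The
proofs of the first two theorems play two facts against each other. Let $P$ have very
small height and let $\chi$ be a character of the torus $E(\C)$.

\smallskip
\noindent$\bullet$ The multiples of $P$ are \emph{too well distributed}. The sum of
$\chi$ over the conjugates of $kP$ is, for most $k$, smaller than a sum of random
phases.

\noindent$\bullet$ The \emph{differences} of conjugates of $P$ also have small height.
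Their equidistribution forces the same sum to have the mean square of a random one.
\smallskip

\noindent The second fact requires the differences to be mostly distinct. We show that
either this holds within a suitable block of conjugates, or some other conjugate has
small degree over $K(P)$, in which case we work over $K(P)$.

In Section 2 we turn the height into a positive definite kernel, using the facts
reviewed in Appendix A. In Section 3 we prove Theorems \ref{main} and \ref{twotrans},
up to a statement about finite groups that is established in Section 4. Theorem
\ref{nonint} is proved in Section 5, and Section 6 relates our arguments to earlier work.

\section{N\'eron functions revisited}

Let $G:=\operatorname{Gal}(\Kb/K)$, with Haar probability measure $d\sigma$. The space
$V:=E(\Kb)\otimes\R$ is Euclidean with squared norm $\hh$, and $G$ acts on it by
isometries. We fix a large integer $n$, which later is the degree of the point under
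consideration, and set
\[
L:=\log n,\qquad M:=n^2 .
\]

\subsection{A massive regularization}

At an archimedean place, write $E(\C)=\C/(\Z\tau+\Z)$ and
$\tau_2:=\operatorname{Im}(\tau)$. For $\xi\in\Z\tau+\Z$ put
$\chi_\xi(z):=\exp(\frac{2\pi i}{\tau_2}\operatorname{Im}(\xi\overline z))$. The N\'eron
function is the Green's function of the torus, with Fourier series
\begin{equation}\label{green}
\lambda(z)=\frac{\tau_2}{2\pi}\sum_{\xi\ne0}\frac{\chi_\xi(z)}{|\xi|^2}.
\end{equation}
We remove its singularity by subtracting a massive Green's function, that is, one for the
Helmholtz equation (see \cite[Section 5.2]{BBG}). Define
\[
\lambda^M(z):=\frac{\tau_2}{2\pi}\sum_{\xi\ne0}
\left(\frac1{|\xi|^2}-\frac1{|\xi|^2+M^2}\right)\chi_\xi(z).
\]

\begin{lemma}\label{massive}
The series $\lambda^M$ converges absolutely, its coefficients are positive, and
$\lambda^M(0)\ll L$. For $z\ne0$ in $E(\C)$ we have
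$\lambda^M(z)\le\lambda(z)+\frac{\tau_2}{2\pi M^2}$.
\end{lemma}

\begin{proof}
The coefficients are positive and $\ll\min(|\xi|^{-2},M^2|\xi|^{-4})$, which gives the
first sentence. Comparing Fourier coefficients, we obtain
\[
\lambda(z)-\lambda^M(z)+\frac{\tau_2}{2\pi M^2}
=\frac{\tau_2}{2\pi}\int_0^\infty e^{-tM^2}\sum_{\xi}e^{-t|\xi|^2}\chi_\xi(z)\,dt
\]
almost everywhere. The inner sum is positive by Poisson summation. The claim follows,
since the left-hand side is continuous for $z\neq0$.
\end{proof}

\subsection{Reformulation of the height}

With the notation of Appendix A, define for $Q\in E(\Kb)$
\[
\Phi(Q):=\sum_{v\mid\infty}c_v\lambda_v^M(Q)
+\frac12\sum_{\substack{v\nmid\infty\\|j|_v>1}}c_v\log|j|_v\,\mathbf B_2(x_v(Q)),
\qquad f(Q):=\int_G\Phi(\sigma Q)\,d\sigma .
\]
The function $\Phi$ is real and even. It is an absolutely convergent combination
$\sum_\chi a_\chi\chi$ of characters of $E(\Kb)$ with $a_\chi\ge0$. Lemma \ref{massive} and
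Appendix A give
\begin{equation}\label{fbound}
0\le f(O)\ll L,\qquad f(Q)\le\hh(Q)+O\left(n^{-4}\right)\quad(Q\ne O).
\end{equation}

We single out one character $\chi$ with $a_\chi\gg1$. In Section 3 it is $\chi_1$ at a
fixed archimedean place, and in Section 5 it is $e^{2\pi ix_v}$. Put
$f_\chi(Q):=\int_G\chi(\sigma Q)\,d\sigma$. For finitely supported functions
$w,w':E(\Kb)\to\R$, define
\begin{align*}
\cE(w,w')&:=\sum_{Q,Q'}w(Q)w'(Q')f(Q-Q'),\\
\cE_\chi(w,w')&:=\int_G\widehat w(\sigma)\overline{\widehat{w'}(\sigma)}\,d\sigma,
\qquad\text{where}\quad\widehat w(\sigma):=\sum_Qw(Q)\chi(\sigma Q).
\end{align*}
Since $\cE$ is the sum of the forms $a_\psi\cE_\psi$ over all characters $\psi$ occurring in
$\Phi$, both $\cE_\chi$ and $\cE-a_\chi\cE_\chi$ have positive semidefinite Gram matrices.

Let $w,w'$ be probability measures supported on points of height at most $h$, where
$h\ge n^{-3}$. Then $\hh(Q-Q')\le4h$ on the supports, so \eqref{fbound} yields, for large $n$,
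\begin{equation}\label{energy}
\cE(w,w')\le f(O)\sum_Qw(Q)w'(Q)+5h .
\end{equation}

\section{Galois orbits of small points}

\subsection{Two estimates}

We begin with an equidistribution statement for multiples of a point.

\begin{lemma}\label{equi}
Let $Q$ be a non-torsion point and $\cK$ a non-empty finite set of positive integers. If
$h\ge n^{-3}$ and $\hh(kQ)\le h$ for all $k\in\cK$, then
\[
\left|\frac1{|\cK|}\sum_{k\in\cK}f_\chi(kQ)\right|^2
\ll\frac L{|\cK|^2}\sum_{k\in\cK}\frac1{\deg(kQ)}+h .
\]
\end{lemma}

\begin{proof}
Let $w$ be the average over $k\in\cK$ of the uniform measures on the Galois orbits of $kQ$.
These orbits are disjoint, because their heights differ. As $w$ is $G$-invariant, the
left-hand side equals $\cE_\chi(w,w)\le a_\chi^{-1}\cE(w,w)$. Now apply \eqref{energy}.
\end{proof}

For a set $B$ of $b$ points, we measure the equidistribution of its differences by
\[
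\Err(B,\cK):=\frac1{b^2}\sum_{\substack{y,y'\in B\\y\ne y'}}
\left|\frac1{|\cK|}\sum_{k\in\cK}f_\chi\big(k(y-y')\big)\right|.
\]

\begin{proposition}\label{welch}
There is a constant $C_1=C_1(E,K)$ with the following property. Let $H\le G$ be an open
subgroup of index $m$, let $B$ be an $H$-stable set of $b$ points that are distinct in $V$,
let $\cT$ be a finite set of points fixed by $H$, and let $h\ge n^{-3}$. Assume that
\begin{itemize}
\item[(a)] the sets $kB+t$, for $(k,t)\in\cK\times\cT$, are pairwise disjoint and consist of
points of height at most $h$;
\item[(b)] $|\cK||\cT|\ge C_1mL^2$;
\item[(c)] $\Err(B,\cK)\le\frac1{2b}$.
\end{itemize}
Then $h\gg b^{-1}m^{-\frac23}L^{-\frac13}$.
\end{proposition}

\begin{proof}
We may assume that $h\le\frac1b$. Let $w_1,\dots,w_S$ be the uniform probability measures on
the $S=|\cK||\cT|$ sets in (a), and let $\Gamma$ and $\Gamma_\chi$ be their Gram matrices for
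$\cE$ and $\cE_\chi$.

We first bound $\tr(\Gamma^2)$ from below. The diagonal entry of $\Gamma_\chi$ belonging to
$kB+t$ is
\[
\frac1b+\frac1{b^2}\sum_{y\ne y'}f_\chi\big(k(y-y')\big).
\]
Thus (c) gives $\tr(\Gamma_\chi)\ge\frac S{2b}$. Each $\widehat w_i(\sigma)$ depends only on
the coset $\sigma H$, so $\Gamma_\chi$ has rank at most $m$. Since
$0\le a_\chi\Gamma_\chi\le\Gamma$ as Hermitian matrices, we obtain
\begin{equation}\label{lower}
\tr\left(\Gamma^2\right)\ge a_\chi^2\tr\left(\Gamma_\chi^2\right)
\ge\frac{a_\chi^2\tr(\Gamma_\chi)^2}m\gg\frac{S^2}{b^2m}.
\end{equation}

We next bound it from above. By \eqref{energy}, the off-diagonal entries of $\Gamma$ are at
most $\alpha:=5h$, and the diagonal entries are at most some $\Lambda$ with
$\alpha\le\Lambda\ll\frac Lb$. Write $\Gamma_{il}=\la v_i,v_l\ra$ with real vectors $v_i$, and
put
\[
p_{il}:=\max(-\Gamma_{il},0),\qquad \gamma_i:=\sum_lp_{il},\qquad q_i:=\sum_lp_{il}^2 .
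\]
We have $q_i=-\la v_i,\sum_lp_{il}v_l\ra$. The Cauchy--Schwarz inequality gives
$q_i^2\le\Lambda(\Lambda q_i+\alpha\gamma_i^2)$, and hence
$q_i\le\Lambda^2+\sqrt{\Lambda\alpha}\,\gamma_i$. Moreover $\sum_{i,l}\Gamma_{il}\ge0$, so
$\sum_i\gamma_i\le S\Lambda+S^2\alpha$. Therefore
\[
\tr\left(\Gamma^2\right)\le S\Lambda^2+S^2\alpha^2+\sum_iq_i
\le3S\Lambda^2+2S^2\Lambda^{\frac12}\alpha^{\frac32}.
\]
Comparing with \eqref{lower}, we find that $1\ll mL^2S^{-1}+mL^{\frac12}(bh)^{\frac32}$. If
$C_1$ is large enough, then the first term can be absorbed, and the claim follows.
\end{proof}

In the next two subsections, $A$ denotes a large constant depending on $E$ and $K$, and
implied constants do not depend on it. By Northcott's theorem, non-torsion points of bounded
degree have height bounded away from zero. We may thus take $n$ large in terms of $A$.

\subsection{Doubly transitive Galois groups}

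This is the simplest example of the method.

\begin{proof}[Proof of Theorem \ref{twotrans}]
Put $n=D$ and let $Z$ be the set of conjugates of $P$. Distinct points of $Z$ all have the
same distance in $V$. If this distance is zero, then their sum is a non-torsion point of
$E(K)$ of height $n^2\hh(P)$, and we are done. Otherwise $Z$ is a regular simplex, so its
$n(n-1)$ nonzero differences are distinct in $V$. As $G$ permutes them transitively, we have
$\deg(k(y-y'))\ge n(n-1)$ for all $k\ge1$ and $y\ne y'$ in $Z$.

Suppose that $\hh(P)\le A^{-3}n^{-2}L^{-4}$. Let $\cK$ consist of the positive integers up to
$AL^2$, and put $h:=4A^{-1}n^{-2}$. Lemma \ref{equi} gives
$\Err(Z,\cK)\ll A^{-\frac12}n^{-1}$. For large $A$, Proposition \ref{welch} therefore applies
with $H=G$, $B=Z$, and $\cT=\{O\}$. It yields $h\gg n^{-1}L^{-\frac13}$, a contradiction.
\end{proof}

\subsection{Arbitrary Galois groups}

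In general, many pairs of conjugates can have the same difference. For a finite subset $B$ of
a real vector space, put
\[
r_B(x):=\#\left\{(y,y')\in B^2:y-y'=x\right\}.
\]
The sum $\sum_xr_B(x)^2$ is the \emph{additive energy} of $B$.

\begin{proposition}\label{group}
Let a finite group $H$ act by isometries on a Euclidean vector space, and let $B=Hz$ be an
orbit of size $b$. Assume that the stabilizer of the line $\R z$ is a maximal proper subgroup
of $H$, and that every orbit of $H_z$ on $B\setminus\{\pm z\}$ has more than $7b^{\frac34}$
elements. Then $\sum_xr_B(x)^2\le600b^2$.
\end{proposition}

We postpone the proof to Section 4 and first deduce Theorem \ref{main}. Among the non-torsion
points of degree at most $D$, choose $P$ minimizing $\hh(P)\deg(P)^{\frac52}$. Such a point
exists by Northcott's theorem. Let $n:=\deg(P)$ and let $Z$ be the set of conjugates of $P$.

\begin{lemma}\label{extremal}
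The points of $Z$ are distinct in $V$. If $Q=y-y'$ with $y\ne y'$ in $Z$, then
$\deg(kQ)\ge\frac12nk^{-\frac45}$ for all $k\ge1$. Moreover, $\deg(kQ)=\deg(Q)$ for all but at
most $2\log_2n$ primes $k$.
\end{lemma}

\begin{proof}
Suppose that exactly $r$ conjugates equal $P$ in $V$. Their sum has height $r^2\hh(P)$ and
degree at most $\frac nr$, so minimality forces $r=1$. The second claim also follows from
minimality, since $0<\hh(kQ)\le4k^2\hh(P)$.

Finally, let $k_1,\dots,k_t$ be distinct primes with $\deg(k_iQ)<\deg(Q)$. Choose
$\sigma_i\in G$ such that $\sigma_iQ-Q$ has order $k_i$. For $e_1,\dots,e_t\in\{0,1\}$, the
point $\sigma_1^{e_1}\cdots\sigma_t^{e_t}Q-Q$ has order $\prod_ik_i^{e_i}$. Hence
$2^t\le\deg(Q)\le n^2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
By the choice of $P$, it suffices to derive a contradiction from
\[
\hh(P)\le A^{-3}n^{-\frac52}L^{-4}.
\]
Using Lemma \ref{extremal}, we identify $Z$ with its image in $V$. Let $G_P$ be the stabilizer
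of $P$. We distinguish two cases.

\smallskip
\emph{Case 1: some $G_P$-orbit $B\subset Z\setminus\{\pm P\}$ has size $b\le7n^{\frac34}$.}
Take $H:=G_P$, so that $m=n$. Put
\[
N:=An^{\frac12}L^2,\qquad h:=4A^{-1}n^{-\frac32}.
\]
Let $\cK$ be the set of primes up to $N$, and let $\cT:=\{lP:1\le l\le N\}$. We check the
hypotheses of Proposition \ref{welch}.

All points of $B$ have the same component along $P$, and their components orthogonal to $P$
have the same nonzero length. Thus a point of $kB+lP$ determines first $k$ and then $l$. Its
height is at most $4N^2\hh(P)\le h$, so (a) holds. Since $|\cK|\gg\frac NL$, we have
$|\cK||\cT|\gg A^2nL^3$, which gives (b).

For $Q=y-y'$ with $y\ne y'$ in $B$, Lemma \ref{extremal} shows that
\[
\sum_{k\in\cK}\frac1{\deg(kQ)}\le\frac{2|\cK|}n+\frac{4N^{\frac45}\log_2n}n\ll\frac{|\cK|}n .
\]
Lemma \ref{equi} then gives
\[
\Err(B,\cK)^2\ll\frac L{n|\cK|}+h\ll A^{-1}n^{-\frac32}\ll A^{-1}b^{-2}.
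\]
So (c) holds for large $A$. We conclude that
$h\gg b^{-1}n^{-\frac23}L^{-\frac13}\gg n^{-\frac{17}{12}}L^{-\frac13}$. This is a
contradiction, because $\frac{17}{12}<\frac32$.

\smallskip
\emph{Case 2: every $G_P$-orbit in $Z\setminus\{\pm P\}$ has more than $7n^{\frac34}$
elements.} The stabilizer of the line $\R P$ is a proper subgroup of $G$, since $n>2$. Let $H$
be minimal among the subgroups that contain it properly. Put $B:=HP$ and $b:=|B|$. Then
$b>7n^{\frac34}$, so $m=\frac nb<n^{\frac14}$. The group $H$ acts on the span of $B$ through a
finite quotient, to which Proposition \ref{group} applies. Put
\[
N:=An^{\frac14}L^2,\qquad h:=4A^{-1}n^{-2}.
\]
Let $\cK$ be the set of positive integers up to $N$, and let $\cT:=\{O\}$. The sets $kB$ have
distinct heights, which are at most $h$. Thus (a) holds, and so does (b) if $A\ge2C_1$.

Let $O_1,\dots,O_R$ be the orbits of $H$ on ordered pairs of distinct points of $B$, and write
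$|O_i|=bd_i$. The $d_i$ are the sizes of the $G_P$-orbits on $B\setminus\{P\}$, so
$R\le n^{\frac14}$. Let $r_i$ be the common value of $r_B(y-y')$ for $(y,y')\in O_i$, with
differences taken in $V$. The $H$-orbit of $y-y'$ in $V$ has at least $bd_i/r_i$ elements, and
therefore $\deg(k(y-y'))\ge bd_i/r_i$ for every $k\ge1$. Proposition \ref{group} gives
$\sum_id_ir_i\le600b$. By Lemma \ref{equi} and the Cauchy--Schwarz inequality, we obtain
\begin{align*}
\Err(B,\cK)&\ll\sum_{i=1}^R\frac{d_i}b\left(\frac{Lr_i}{Nbd_i}\right)^{\frac12}+h^{\frac12}
=\frac1b\left(\frac LN\right)^{\frac12}\sum_{i=1}^R\left(\frac{d_ir_i}b\right)^{\frac12}
+h^{\frac12}\\
&\ll\frac1b\left(\frac{LR}N\right)^{\frac12}+h^{\frac12}\ll A^{-\frac12}b^{-1}.
\end{align*}
So (c) holds for large $A$. Proposition \ref{welch} yields
$h\gg b^{-1}m^{-\frac23}L^{-\frac13}\ge n^{-1}L^{-\frac13}$, which is again a contradiction.
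\end{proof}

\section{Primitive orbits and the proof of Proposition \ref{group}}

\subsection{A decoding inequality}

If the points of a spherical code are well separated, then an observation that predicts a
random codeword accurately must carry enough information to identify it. We use this in the
following form.

\begin{lemma}\label{decode}
Let $y$ be a random element of a finite set of unit vectors, any two of which have inner
product at most $s<1$. Let $Y$ be a random variable with at most $\nu$ values, and suppose that
each value of the pair $(y,Y)$ has probability at most $p$. Let $e$ be a vector-valued function
of $Y$ that does not vanish almost surely. Then
\[
\frac{\rho-s}{1-s}\le\nu p,\qquad\text{where}\quad\rho:=\frac{(\Ex\la y,e\ra)^2}{\Ex|e|^2}.
\]
\end{lemma}

\begin{proof}
Given $Y$, let $\widetilde y$ be an independent copy of $y$. By the Cauchy--Schwarz inequality,
\[
\rho\le\Ex\big|\Ex(y\mid Y)\big|^2=\Ex\la y,\widetilde y\ra
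\le s+(1-s)\Pr(y=\widetilde y).
\]
Moreover,
\[
\Pr(y=\widetilde y)=\sum_{a,c}\Pr(y=a,Y=c)\Pr(y=a\mid Y=c)\le\nu p .\qedhere
\]
\end{proof}

\subsection{Proof of Proposition \ref{group}}

We first make two reductions. Replace $H$ by the group of isometries of the span of $B$
generated by $H$ and $-1$, and replace $B$ by $B\cup(-B)$. This at most doubles $b$, and it
decreases neither the energy nor the orbits of $H_z$. Since $7\cdot2^{-\frac34}>4$, we may
assume that $-1\in H$, that $\pm H_z$ is maximal in $H$, and that
\begin{equation}\label{subdeg}
\text{every orbit of $H_z$ on $B\setminus\{\pm z\}$ has more than $4b^{\frac34}$ elements.}
\end{equation}
It then suffices to bound the energy by $150b^2$.

The span of $B$ has an irreducible constituent $W$ with $\dim W\ge2$. Indeed, otherwise $H$
would be an elementary abelian $2$-group, so that $\pm H_z$ would have index $2$ and $b\le4$,
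contrary to \eqref{subdeg}. Let $U\subset W$ be the subspace fixed by $H_z$. For
$0\ne u\in U$, the stabilizer of $\R u$ contains $\pm H_z$ and is not $H$. It thus equals
$\pm H_z$, and $gz\mapsto gu$ is a bijection $B\to Hu$. The projection of $z$ to $W$ is such a
vector $u$. Projection preserves linear relations, so it does not decrease the energy. Hence we
may assume that $z$ is a unit vector in $U$.

Define
\[
s:=\max\left\{\la gu,u\ra:u\in U,\ |u|=1,\ g\in H\setminus\pm H_z\right\}<1 .
\]
Since $-1\in H$, this also bounds the absolute values of these inner products. Let
$\mathcal G\subset H\setminus\pm H_z$ be a non-empty union of double cosets of $H_z$ that is
closed under inversion. The average $T_{\mathcal G}$ of its elements is a symmetric operator on
$U$, and so
\begin{equation}\label{norm}
|T_{\mathcal G}u|\le s|u|\qquad(u\in U).
\end{equation}

\smallskip
\emph{Step 1: $s\le0.34$.} Let $u$ and $g$ attain the maximum, and take
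$\mathcal G=H_zgH_z\cup H_zg^{-1}H_z$. Then $\la T_{\mathcal G}u,u\ra=s$, and \eqref{norm} forces
$T_{\mathcal G}u=su$. Call the points of $g'\mathcal Gu$ the neighbors of $g'u$. By
\eqref{subdeg}, each point of $Hu$ has $\Delta>4b^{\frac34}$ neighbors.

Choose $y$ uniformly in $Hu$, and then choose four neighbors $y_1,\dots,y_4$ of $y$ uniformly and
independently. We have $\Ex(y_i\mid y)=sy$. For $e:=y_1+\dots+y_4$, this gives
$\Ex\la y,e\ra=4s$ and $\Ex|e|^2=4+12s^2$. We apply Lemma \ref{decode} with
$Y=(y_1,\dots,y_4)$, $\nu=b^4$, and $p=b^{-1}\Delta^{-4}$, and obtain
\[
\frac{s(3s-1)}{1+3s^2}\le\frac{b^3}{\Delta^4}<\frac1{256}.
\]
The left-hand side is increasing for $s\ge\frac13$ and exceeds $0.005$ at $s=0.34$. This proves
the claim.

\smallskip
\emph{Step 2: the energy.} Suppose that $x=y_1-y_2\ne0$ satisfies $r_B(x)\ge3$. Then
$x=y_3-y_4$ with $y_3\notin\{y_1,-y_2\}$. Expanding $|y_3-y_1+y_2|^2=1$ and using Step 1, we get
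\[
\la y_1,y_2\ra=1-\la y_1,y_3\ra+\la y_2,y_3\ra\ge0.32 .
\]
Join two points of $B$ by an edge if their inner product lies in $[0.32,0.34]$. Let $\Delta$ now
denote the valency of this graph, and let $r$ be the largest value of $r_B$ on the difference of
an edge (with $r=0$ if there are no edges). Separating $x=0$, the differences of edges, and all
other $x$, we find that
\begin{equation}\label{split}
\sum_xr_B(x)^2\le b^2+rb\Delta+2b^2 .
\end{equation}

We may assume that there is an edge. Let $X$ be the $H$-orbit of a difference for which $r$ is
attained. Choose $(y,y')$ uniformly among the $r|X|$ pairs with $y-y'\in X$, so that $y$ is
uniform in $B$. Then choose a point $y''$ joined to $y$, uniformly and independently of $y'$. Put
\[
Y:=(y-y',y''),\qquad e:=y-y'+\tfrac12y''.
\]
We can take $\nu=|X|b$ and $p=(r|X|\Delta)^{-1}$.

Since $X=-X$, both relations used here are symmetric. By \eqref{norm}, the vectors
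$c':=\Ex(y'\mid y)$ and $c'':=\Ex(y''\mid y)$ have length at most $0.34$. Their inner products
with $y$ are at least $0.32$. Each of them thus makes an angle less than $\frac\pi4$ with $y$, so
$\la c',c''\ra\ge0$. It follows that
\begin{align*}
\Ex\la y,e\ra&\ge1-0.34+0.16=0.82,\\
\Ex|e|^2&=\Ex|y-y'|^2+\tfrac14+\Ex\la y-c',c''\ra\le1.36+0.25+0.34=1.95 .
\end{align*}
Hence $\rho>0.3448$. Lemma \ref{decode}, with $0.34$ in place of $s$, gives
$\frac b{r\Delta}\ge\frac{0.0048}{0.66}>\frac1{140}$. By \eqref{split}, the energy is at most
$143b^2$. \qed

\section{Multiplicative reduction and the proof of Theorem \ref{nonint}}

Enlarging $K$, we may assume that $E$ has split multiplicative reduction at a place $v$, with
Tate parameter $q$. Let $P$ be a non-torsion point, whose degree $n$ we may assume to be large.
Take $\chi:=e^{2\pi ix_v}$, and let $\mu$ be the distribution of $x_v(\sigma P)\in\R/\Z$ for
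$\sigma\in G$. Its Fourier coefficients are the numbers $f_\chi(kP)$. Put
\[
\delta:=n^{-\frac37},\qquad\omega:=\frac1{\delta n\ord_v(q)}=\frac{n^{-\frac47}}{\ord_v(q)}.
\]
We show that $\mu$ has either a heavy atom or a gap around $0$, and that each of these bounds the
height.

\subsection{A heavy atom}

Suppose that $\mu(\{\theta\})\ge\omega$ for some $\theta$. For a positive integer $N\le n$,
consider
\[
\Sigma:=\sum_{|k|<N}\left(1-\frac{|k|}N\right)\big(1+\cos(2\pi k\theta)\big)f(kP).
\]
Let $F_N\ge0$ be the Fej\'er kernel on $\R/\Z$, so that $F_N(0)=N$. If a character $\psi$
occurring in $\Phi$ has $\psi(\sigma P)=e^{2\pi i\varphi}$, then its contribution at $\sigma$ is
$a_\psi$ times
\[
F_N(\varphi)+\tfrac12F_N(\varphi+\theta)+\tfrac12F_N(\varphi-\theta)\ge0 .
\]
Keeping only $\psi=\chi$ and $\varphi=\theta$, we get $\Sigma\gg N\omega$. The weights in
$\Sigma$ are nonnegative, so \eqref{fbound} gives $\Sigma\ll L+N^3\hh(P)$. Choosing $N$ to be a
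large constant multiple of $\frac L\omega$, we obtain
\[
\hh(P)\gg\omega^3L^{-2}\gg n^{-\frac{12}7}L^{-2}.
\]

\subsection{A gap}

Now suppose that every atom of $\mu$ has mass less than $\omega$. If $x_v(\sigma P)$ has order
$e$ in $\R/\Z$, then $K_v(\sigma P)$ has ramification index at least $e/\ord_v(q)$ over $K_v$.
All conjugates of $\sigma P$ over $K_v$ have the same image under $x_v$, so this atom has mass at
least $e/(n\ord_v(q))$. A nonzero rational point of $(-\delta,\delta)$ has order greater than
$\frac1\delta$, and thus cannot be an atom. Therefore
\begin{equation}\label{gap}
\mu\big((-\delta,\delta)\big)=\mu(\{0\})<\omega\le\tfrac\delta2 .
\end{equation}

To use Lemma \ref{equi}, we need to control $\deg(kP)$. Let $P_1,\dots,P_r$ be the conjugates
that differ from $P$ by a torsion point. Then $T:=\sum_iP_i-rP$ is a torsion point of $E(K(P))$.
Masser \cite{Ma} proved that $E$ has $\ll d\log d$ torsion points over any extension of $K$ of
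degree $d\ge2$, so $T$ has order $t\ll n^2$. If $\sigma P=P_i$, then $r(P_i-P)=T-\sigma T$. Hence
$\ell:=rt\ll n^3$ annihilates every $P_i-P$. It follows that
$\deg(kP)\ge n\gcd(k,\ell)^{-2}$, and Lemma \ref{equi} with one multiplier gives
\[
|f_\chi(kP)|\ll\gcd(k,\ell)L^{\frac12}n^{-\frac12}+|k|\,\hh(P)^{\frac12}\qquad(k\ne0).
\]

Fix a smooth function $g:\R\to[0,1]$ supported in $(-1,1)$ with integral $1$, and let
$\widehat g$ be its Fourier transform. We integrate the periodization of $g(\frac x\delta)$
against $\mu$. By \eqref{gap},
\[
\frac\delta2\le\sum_{k\ne0}\delta\,|\widehat g(\delta k)|\,|f_\chi(kP)| .
\]
Uniformly for $y>0$, we have $\sum_{k\ne0}y|\widehat g(yk)|\ll1$. Since
$\gcd(k,\ell)\le\sum_{d\mid k,\,d\mid\ell}d$, the sum
$\sum_{k\ne0}\delta|\widehat g(\delta k)|\gcd(k,\ell)$ is $\ll\sum_{d\mid\ell}1=n^{o(1)}$. Also
$\sum_k\delta|k\widehat g(\delta k)|\ll\delta^{-1}$. Thus
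\[
\delta\ll n^{-\frac12+o(1)}+\delta^{-1}\hh(P)^{\frac12}.
\]
As $\frac37<\frac12$, we conclude that $\hh(P)\gg\delta^4=n^{-\frac{12}7}$. This completes the
proof of Theorem \ref{nonint}. \qed

\section{Comparison to the literature}

Masser \cite{Ma} deduced \eqref{masser} by counting the points of small height over one number
field and applying the count to the multiples of $P$. Galateau and Mah\'e \cite{GM} used the same
count to obtain stronger bounds when $K(P)/K$ is Galois.

Averaging N\'eron functions over differences of points goes back to Hindry and Silverman
\cite{HS}. Lemma \ref{massive} is a variant of Elkies' smoothing by the heat kernel
\cite[Chapter VI]{Lang}, and Lemma \ref{equi} is a form of the discrepancy inequality of Baker and
Petsche \cite{BP}. In Proposition \ref{welch}, the lower bound \eqref{lower} is Welch's argument
\cite{We}. The treatment of the negative entries follows an argument of Balla, from his work on
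Tiet\"av\"ainen's conjecture about binary codes with distance close to half their length. Lemma
\ref{decode} is a version of the Johnson bound for list decoding.

The weighted Fej\'er sum in Section 5.1 is the device of Blanksby and Montgomery \cite{BM}. Fej\'er
averaging at a place of multiplicative reduction, together with ramification, underlies \cite{HS}
and \cite{Da}. What we add there is the gap argument of Section 5.2.

The main new steps for Theorem \ref{main} are the use of differences of conjugates to bound
$\tr(\Gamma_\chi)$ from below, and the division into cases that Proposition \ref{group} makes
possible. The classification of finite simple groups is not used.

\section{Outlook}

It would be interesting to prove Theorem \ref{twotrans} without the hypothesis on the Galois
group. Case 1 of the proof of Theorem \ref{main} is weakest when the stabilizer of $P$ has an orbit
of about $n^{\frac34}$ conjugates. A version of Proposition \ref{group} with a smaller exponent is
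therefore a natural next step. We do not know how small that exponent can be taken.

\appendix
\section{Review of N\'eron local heights}

We recall the facts that we need from \cite[Chapter VI]{Si}. For each place $v$ of $K$, fix an
embedding $\Kb\to\overline{K_v}$. Let $|\cdot|_v$ extend the standard absolute value of $\Q_v$,
and put $c_v:=[K_v:\Q_v]/[K:\Q]$. The normalized N\'eron function $\lambda_v$ does not depend on
the Weierstrass model and is unchanged by finite extensions. For $Q\ne O$ we have
\[
\hh(Q)=\sum_vc_v\int_G\lambda_v(\sigma Q)\,d\sigma .
\]

If $v$ is finite and $|j|_v\le1$, then $E$ has potentially good reduction and $\lambda_v\ge0$.

If $v$ is finite and $|j|_v>1$, then $E(\overline{K_v})\cong\overline{K_v}^{\,\times}/q^{\Z}$. The
map $x_v(u):=\log|u|_v/\log|q|_v$ is a homomorphism to $\Q/\Z$, and
\[
\lambda_v\ge\tfrac12\log|j|_v\,\mathbf B_2(x_v),\qquad\text{where}\quad
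\mathbf B_2(x):=\sum_{k\ne0}\frac{e^{2\pi ikx}}{2\pi^2k^2}.
\]
When the reduction is split multiplicative, this isomorphism commutes with
$\operatorname{Gal}(\overline{K_v}/K_v)$ and identifies $E(F)$ with $F^\times/q^\Z$ for every finite
extension $F$ of $K_v$.

If $v$ is archimedean, then
\[
\lambda_v(z)=-\log\left|\frac{\vartheta_1(z;\tau)}{\eta(\tau)}\right|
+\frac{\pi\operatorname{Im}(z)^2}{\tau_2},
\]
with the Jacobi theta function $\vartheta_1$ and the Dedekind eta function $\eta$. Its Fourier series
is \eqref{green} by Kronecker's second limit formula; see for example \cite[Appendix A]{BBG}.

\begin{thebibliography}{99}
\bibitem{AM} M. Anderson and D. Masser, \emph{Lower bounds for heights on elliptic curves},
Math. Z. \textbf{174} (1980), 23--34.
\bibitem{BP} M. Baker and C. Petsche, \emph{Global discrepancy and small points on elliptic curves},
Int. Math. Res. Not. (2005), no. 61, 3791--3834.
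\bibitem{BBG} M. Berg, K. Bringmann, and T. Gannon, \emph{Massive deformations of Maass forms and
Jacobi forms}, Commun. Number Theory Phys. \textbf{15} (2021).
\bibitem{BM} P. Blanksby and H. Montgomery, \emph{Algebraic integers near the unit circle},
Acta Arith. \textbf{18} (1971), 355--369.
\bibitem{Da} S. David, \emph{Points de petite hauteur sur les courbes elliptiques},
J. Number Theory \textbf{64} (1997), 104--129.
\bibitem{GM} A. Galateau and V. Mah\'e, \emph{Some consequences of Masser's counting theorem on
elliptic curves}, Math. Z. \textbf{285} (2017), 613--629.
\bibitem{HS} M. Hindry and J. Silverman, \emph{On Lehmer's conjecture for elliptic curves},
S\'eminaire de Th\'eorie des Nombres, Paris 1988--1989, Progr. Math. \textbf{91}, Birkh\"auser, 1990,
103--116.
\bibitem{Lang} S. Lang, \emph{Introduction to Arakelov theory}, Springer, 1988.
\bibitem{La} M. Laurent, \emph{Minoration de la hauteur de N\'eron--Tate}, S\'eminaire de Th\'eorie des
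Nombres, Paris 1981--1982, Progr. Math. \textbf{38}, Birkh\"auser, 1983, 137--151.
\bibitem{Ma} D. Masser, \emph{Counting points of small height on elliptic curves},
Bull. Soc. Math. France \textbf{117} (1989), 247--265.
\bibitem{Si} J. Silverman, \emph{Advanced topics in the arithmetic of elliptic curves},
Grad. Texts in Math. \textbf{151}, Springer, 1994.
\bibitem{We} L. Welch, \emph{Lower bounds on the maximum cross correlation of signals},
IEEE Trans. Inform. Theory \textbf{20} (1974), 397--399.
\end{thebibliography}

\end{document}
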